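# The Maxwell–Dirac Equations with a Dirac Sea: Well-Posedness without Cut-off

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1934 Dirac and Heisenberg proposed to couple Maxwell's equations to the renormalized current of the Dirac sea. We prove that the initial value problem for this system is locally well posed in 3+1 dimensions, with no ultraviolet cut-off and no assumption of symmetry or smallness. Smooth Hadamard data have a smooth development exactly when they satisfy the necessary compatibility conditions. The maximal development is unique up to gauge and is of Hadamard form. The proof starts from the locally gauge-transformed projector kernel of Deckert and Merkl. Its phase cancels in the linear response of the current, and we show that the response therefore equals a universal logarithmic term up to an operator that loses only one derivative.

## 1 Introduction and Setup

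We study the semiclassical, or mean-field, form of quantum electrodynamics. A quantized Dirac field with two-point function $\omega$ moves in a classical potential $A$, and its current is a source for that potential:
$$D\omega=0,\qquad \omega\overleftarrow D=0,\qquad \partial^\nu F_{\nu\mu}=e^2j_\mu[A,\omega]+J_\mu .\tag{1}$$
Here $D$ is the Dirac operator of mass $m\ge0$, the charge $e\neq0$ is absorbed in $A$, and $F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu$. The external current $J$ is real, smooth and conserved, and may be zero. The current $j$ is obtained by subtracting the singular part of $\omega$. The system goes back to Dirac [D] and Heisenberg [He].

For finitely many wave functions and no sea, local existence is due to Gross [G]. With the sea, Hainzl, Lewin and Sparber [HLS] proved global existence for a model with a momentum cut-off and only the Coulomb interaction. Static solutions with magnetic fields were constructed in [GHLS] under Pauli–Villars regularization. The renormalized equations have been studied numerically for homogeneous fields [K] and, for scalar matter, in 1+1 dimensions [SZ]. For the analogous problem in gravity, existence is known for cosmological spacetimes [PS, MPS]. Juárez-Aubry, Kay, Miramontes and Sudarsky [JKMS] discuss the general initial value problem, with electrodynamics as a model case, and conjecture that Hadamard data have a Hadamard development. We know of no earlier existence theorem for (1) in 3+1 dimensions without cut-off or symmetry.

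The obstacle is a loss of derivatives. The current is a nonlocal functional of $A$, and direct estimates of it cost many derivatives, while Maxwell's equations return only one. Its leading part is even slightly more singular than the Maxwell operator.

Our starting point is the idea of Deckert and Merkl [DM], who treat a prescribed potential. They multiply the free projector kernel by a local gauge phase, add an explicit correction, and show that the result solves the Dirac equation up to a less singular error. We carry this approximation to higher order, as in the expansions of [D, F], and use it to control how $j$ depends on $A$.

We first define $j$. Write $z=x-y$, $\sigma=-z_\mu z^\mu$ and $\hat v=\gamma^\mu v_\mu$. Put $\nabla^x=\partial^x+iA(x)$ and $\nabla^y=\partial^y-iA(y)$. On matrix-valued kernels $k(x,y)$ let
$$\hat\nabla k=\gamma^\mu\nabla^x_\mu k,\quad k\overleftarrow\nabla=\nabla^y_\mu k\,\gamma^\mu,\quad D=i\hat\nabla-m,\quad \overleftarrow D=-i\overleftarrow\nabla-m,\quad L=\hat\nabla^2+m^2 .$$
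A *bisolution* is a distribution satisfying the first two equations of (1). The gauge phase and its corrections are the smooth kernels given by
$$V_0=\exp\Big(-i\int_0^1z^\mu A_\mu(y+tz)\,dt\Big),\qquad (n+z^\mu\nabla_\mu^x)V_n=-LV_{n-1}\quad(n\ge1).\tag{2}$$
With $V_{-1}=0$, set $U_n=i\hat\nabla V_n+\tfrac i2\hat zV_{n+1}$ for $n\ge-1$. Fix a length $\lambda>0$ and put
$$h_{-1}=-\frac1{\pi^2\sigma^2},\quad h_0=-\frac1{4\pi^2\sigma},\quad h_1=\frac{\log(\sigma/\lambda^2)}{16\pi^2},\quad h_n=-\frac14\int_0^\sigma h_{n-1}\quad(n\ge2).$$
These are read as boundary values at $z^0+i0$. The *dressed kernel* of order $N$ is
$$p_N=\sum_{n=-1}^N(U_n+mV_n)\,h_n .\tag{3}$$

**Definition 1.1 (Current).** A bisolution $\omega$ is *Hadamard* if, for every $l$, the difference $\omega-p_N$ is $C^l$ near the diagonal for large $N$. Its current is
$$j^\mu[A,\omega](x)=\operatorname{tr}\gamma^\mu(\omega-p_N)(x,x).$$

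Since $h_n(0)=0$ for $n\ge2$, this does not depend on $N\geq2$. It is the usual point-splitting prescription. Its known ambiguity, a multiple of $\partial^\nu F_{\nu\mu}$, is a charge renormalization [Z].

**Definition 1.2 (Data and Developments).** A *datum* consists of a real smooth potential $A^0$ on $\mathbb R^4$ and a bisolution $\omega^0$ for it. We require that $\omega^0-p_N$ be $C^l$ on $\mathbb R^4\times\mathbb R^4$ for every $l$ and large $N$, and that $\omega^0\gamma^0$ at time zero be the kernel of an operator $0\le Q\le1$. The *defect* of the datum is
$$f_\mu=1_{\{x^0\ge0\}}\big(e^2j_\mu[A^0,\omega^0]+J_\mu-\partial^\nu F^0_{\nu\mu}\big).$$
The datum is *compatible* if $f$ vanishes to infinite order at $x^0=0$.

A *region* is a relatively open set $\mathcal O\subset\{x^0\ge0\}$ that contains $\{x^0=0\}$ and, with each point, its causal past in $\{x^0\geq0\}$. A *development* is a solution of (1) on a region, with $A$ real and smooth and $\omega$ Hadamard, such that at time zero $A$ has the Taylor series of $A^0$ and $\omega$ coincides with $\omega^0$.

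Thus only the Taylor series of $A^0$ and the operator $Q$ enter. Compatibility comprises Gauss' law and the conditions obtained by evaluating (1) and its time derivatives at time zero.

### 1.1 Main Results

**Theorem 1.3 (Existence and Uniqueness).** *Let $m\ge0$, $e\ne0$ and $\lambda>0$ be arbitrary.*

1. *A datum has a development if and only if it is compatible.*
2. *A compatible datum has a maximal development. Every development is gauge equivalent to a restriction of it.*
3. *Suppose two data agree on a ball at time zero and the external currents agree on its domain of dependence. Then the developments are gauge equivalent in that domain, wherever both exist.*

The second result bounds the lifespan. Fix $\mathbf x_*\in\mathbb R^3$ and $0<T_0<R$, and consider the truncated cones
$$\Omega_T=\{x:\ -1\le x^0\le T,\ |\mathbf x-\mathbf x_*|\le R-x^0\},\qquad 0\le T\le T_0 .$$
Let $\|\cdot\|_{s,T}$ be the norm of the space-time Sobolev space $H^s(\Omega_T)$. Put $s_0=110$; we have not tried to optimize this number.

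**Theorem 1.4 (Lifespan and Stability).** *For a compatible datum there is a constant $C$ with the following property. If $(\exp(CT)-1)\|f\|^2_{s_0-1,T}\le1$, then (1) has a smooth solution with this datum on $\Omega_T\cap\{x^0\geq0\}$. In the gauge $\partial\cdot(A-A^0)=0$, with $A=A^0$ at negative times, it satisfies*
$$\|A-A^0\|^2_{s_0,T}\le(\exp(CT)-1)\,\|f\|_{s_0-1,T}^2 .$$
*The constant depends only on $m,e,\lambda,R,T_0$ and on local bounds for finitely many derivatives of $A^0$ and $\omega^0-p_N$, with $N$ a fixed large number. It does not depend on $J$.*

In particular, an approximate solution with small defect lies close to an exact one.

**Corollary 1.5 (Driving the Vacuum).** *Let $J$ have compact support in $\{x^0>0\}$, and start from $A=0$ and the free Dirac sea. Then (1) has a solution on a slab $[0,T)\times\mathbb R^3$, unique up to gauge. Any $T$ is allowed if $J$ is multiplied by a sufficiently small constant.*

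### 1.2 Outlook

We do not prove global existence. The symbol inverted in (8) below vanishes at the Landau scale $\Lambda$, so our constants grow exponentially in $\Lambda T$. Such runaway modes are familiar from semiclassical gravity [Ho]. We also do not parametrize all compatible data with $J=0$. Finally, the semiclassical Einstein equation is not covered, because there the leading singularity itself depends on the unknown.

### 1.3 Notation and Standard Facts

The metric is $g=\operatorname{diag}(1,-1,-1,-1)$, and $\mathcal Ma=\Box a-\partial(\partial\cdot a)$ is the Maxwell operator. The closed past light cone of $x$ is $\operatorname{Past}(x)$, and $\Gamma$ is the base $\{x^0=-1\}$ of $\Omega_T$. Constants are uniform in $T\in[0,T_0]$. This holds in particular for Sobolev embeddings and extension operators on the convex sets $\Omega_T$.

We use energy estimates and finite propagation speed for the wave and Dirac equations. We also use the Riesz distributions $R_\nu$ [R]. They are entire in $\nu$, Lorentz invariant, homogeneous of degree $2\nu-4$, and supported in the forward cone. Convolution with $R_\nu$ is the retarded operator $\Box^{-\nu}$. We write $\log^q\Box$ for convolution with
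$$E_q=(-\partial_\nu)^qR_\nu\big|_{\nu=0}.$$
The estimates we need for these kernels are in the appendix.

## 2 Proofs

The derivative of $j$ with respect to $A$ has a kernel of the form $\operatorname{tr}\gamma^\mu\omega(x,y)\gamma^\nu\omega(y,x)$. In this product the gauge phases cancel:
$$V_0(x,y)\,V_0(y,x)=1.$$
Hence the worst singularity does not depend on the background and can be inverted once and for all. The next term is also better than its order suggests, because $U_0$ vanishes on the diagonal. What remains loses exactly the one derivative that the wave equation restores.

**Section overview.** Section 2.1 states the properties of the current. Section 2.2 deduces the main results from them. Sections 2.3 and 2.4 prove these properties.

### 2.1 The Current and its Derivative

We allow complex $A$ and $m$, so that Cauchy estimates are available.

**Lemma 2.1.** *Let $A$ be smooth and $N\ge3$.*

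1. *The kernels $Dp_N$ and $p_N\overleftarrow D$ are in $C^{N-3}(\Omega_T\times\Omega_T)$. If $|m|+\|A\|_{C^{3N}(\Omega_T)}\le K$, their norms are at most $C(K)(1+|\log\lambda|)$.*
2. *$(\nabla^x_\mu+\nabla^y_\mu)\operatorname{tr}\gamma^\mu p_N=0$.*
3. *For real $A$ and $m$, $\gamma^0p_N(y,x)^*\gamma^0=p_N(x,y)$.*

**Lemma 2.2.** *Let $5\le q\le N-3$ and $\rho_0\in C^q(\Gamma\times\Gamma)$. There is a unique $\rho\in C^{q-4}(\Omega_T\times\Omega_T)$ that equals $\rho_0$ on $\Gamma\times\Gamma$ and makes $p_N+\rho$ a bisolution. It is holomorphic along complex lines in $(m,A,\rho_0)$. If $|m|+\|A\|_{C^{3N}}+\|\rho_0\|_{C^q}\le K$, then*
$$\|\rho\|_{C^{q-4}}\le C(K)(1+|\log\lambda|).$$

Both lemmas also hold for the boundary values at $z^0-i0$.

Lemma 2.2, applied for all $N$, shows that the Hadamard property propagates. Every bisolution satisfies the identity in Lemma 2.1(2), and on the diagonal $\nabla^x+\nabla^y$ is the total derivative. Hence $\partial\cdot j=0$. By Lemma 2.1(3), $j$ is real for real potentials and Hermitian $Q$. By (2), it is gauge invariant and Poincaré covariant.

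From now on $N=17$ and $r=51$. For a pair $u=(A,\rho_0)$ with smooth $A$, put
$$\|u\|=\|A\|_{C^r(\Omega_T)}+\|\rho_0\|_{C^{14}(\Gamma\times\Gamma)},\qquad j^\mu[u](x)=\operatorname{tr}\gamma^\mu\rho(x,x).$$
A potential $a$ is identified with the pair $(a,0)$. The value $j[u](x)$ depends only on $u$ near $\operatorname{Past}(x)$. The map $j$ is holomorphic along lines and bounded on bounded sets. So it is Fréchet smooth, and for $\|u\|\le K$ Cauchy's estimates give
$$\sup_{\Omega_T}\big|j^{(k)}[u](v_1,\dots,v_k)\big|\le C_k(K)(1+|\log\lambda|)\prod_i\|v_i\| .\tag{4}$$
This remains true with $C^{10}$ in place of $C^{14}$, and with $m$ as a further variable.

Estimate (4) loses $r$ derivatives. The next theorem is the central step.

**Theorem 2.3 (Linear Response).** *Let $\mathcal L$ be the derivative $j'[0]$ for $m=0$, acting on potentials that vanish near $\Gamma$.*

1. *There is a real constant $c_0$ such that $\mathcal L=\dfrac1{12\pi^2}(\log\Box+c_0)\,\mathcal M$.*
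2. *For any $m$, any $u$ with $\|u\|\le K$, and any smooth $a$ vanishing for $x^0\le0$,*
$$\|(j'[u]-\mathcal L)a\|_{0,T}\le C(K)\|a\|_{1,T}.\tag{5}$$

Since $\mathcal L$ does not depend on $u$, Cauchy's estimates applied to (5) give, for $k\ge2$,
$$\|j^{(k)}[u](a,v_2,\dots,v_k)\|_{0,T}\le C_k(K)\,\|a\|_{1,T}\prod_{i\ge2}\|v_i\| .\tag{6}$$

Let $u^0=(A^0,(\omega^0-p_N)|_{\Gamma\times\Gamma})$ come from a datum. Let $\mathcal X_T$ be the space of real smooth potentials on $\Omega_T$ that vanish for $x^0\le0$. For $a\in\mathcal X_T$ define
$$\mathcal N(a)=j[u^0+a]-j[u^0]-\mathcal La .$$
Then $\mathcal N(a)\in\mathcal X_T$ and $\partial\cdot\mathcal N(a)=0$.

**Lemma 2.4.** *Let $a,\tilde a\in\mathcal X_T$.*

1. *If their $C^r$ norms are at most $K$, then $\|\mathcal N(a)-\mathcal N(\tilde a)\|_{0,T}\le C(K)\|a-\tilde a\|_{1,T}$.*
2. *If $s\ge s_0$ and $\|a\|_{s-1,T}\le K$, then $\|\mathcal N(a)\|_{s-1,T}\le C_s(K)\|a\|_{s,T}$.*

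### 2.2 Proofs of Main Results

**Reduction.** Given a development, extend $A$ to negative times by $A^0$. The extension is smooth, and $\omega$ extends by $\omega^0$. Since the defect is the limit from the past of an expression that vanishes in the future, the datum must be compatible.

Conversely, assume compatibility. Then $f$ is smooth and conserved. Write $A=A^0+a$ with $a\in\mathcal X_T$. The bisolution that equals $\omega^0$ in the past is Hadamard and has current $j[u^0+a]$. With $\kappa=e^2/12\pi^2$ and $\log\Lambda^2=1/\kappa-c_0$, system (1) becomes
$$-\kappa\log(\Box/\Lambda^2)\,\mathcal Ma=e^2\mathcal N(a)+f .\tag{7}$$

Following an idea of [MPS], we invert the logarithm. By Lemma A.2, the causal operator
$$G=-\frac1\kappa\int_0^\infty\Lambda^{2\nu}\,\Box^{-\nu}\,d\nu\tag{8}$$
is the inverse of $-\kappa\log(\Box/\Lambda^2)$ on $\mathcal X_T$. It commutes with derivatives and is bounded for $\|\cdot\|_{0,t}$. Apply the energy estimate for the wave equation to all derivatives of order at most $s-1$, and integrate in time. This gives
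$$\|\Box^{-1}Gw\|_{s,t}^2\le C_s\int_0^t\|w\|^2_{s-1,t'}\,dt',\qquad w\in\mathcal X_T,\quad t\le T,\quad s\geq1 .\tag{9}$$

In the gauge $\partial\cdot a=0$, equation (7) reads
$$a=\Box^{-1}G\big(e^2\mathcal N(a)+f\big).\tag{10}$$
Any solution of (10) has $\partial\cdot a=0$, because $\mathcal N(a)$ and $f$ are conserved. So it solves (7). Any solution of (7) is brought into this gauge by adding $\partial\chi$ with $\chi=-\Box^{-1}\partial\cdot a$, which vanishes in the past.

**Proof of Theorem 1.4.** Let $a_0=0$ and $a_{n+1}=\Box^{-1}G(e^2\mathcal N(a_n)+f)\in\mathcal X_T$. Put $\delta=\|f\|_{s_0-1,T}$. If $\|a_n\|_{s_0,T}\le1$, then (9) and Lemma 2.4(2) give
$$\|a_{n+1}\|_{s_0,t}^2\le C\int_0^t\big(\|a_n\|^2_{s_0,t'}+\delta^2\big)\,dt' .$$
With this $C$, induction yields $\|a_n\|^2_{s_0,t}\le(\exp(Ct)-1)\delta^2\le1$ for all $n$ and all $t\le T$.

Now let $s>s_0$, and suppose the iterates are bounded in $H^{s-1}(\Omega_T)$. Lemma 2.4(2) gives a linear integral inequality of the same form at level $s$. Hence the iterates are bounded in $H^s(\Omega_T)$, and by induction in every Sobolev space, with the same $T$.

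By (9) and Lemma 2.4(1),
$$\|a_{n+1}-a_n\|_{1,t}^2\le C'\int_0^t\|a_n-a_{n-1}\|^2_{1,t'}\,dt' .\tag{11}$$
So the sequence converges in $H^1$, and by interpolation in $C^\infty(\Omega_T)$. The limit solves (10) and obeys the stated bound. ∎

**Proof of Theorem 1.3.** The difference of two solutions of (10) satisfies the analogue of (11), so it vanishes by Gronwall's inequality. This argument uses the datum only on the time-zero slice of $\Omega_T$, and $J$ only on $\Omega_T\cap\{x^0\geq0\}$. That proves (3).

Every point of a region lies inside some $\Omega_T$ whose part at non-negative times belongs to the region. Therefore all developments in the gauge $\partial\cdot(A-A^0)=0$ agree on overlaps. Theorem 1.4 with small $T$ provides a solution near each point of $\{x^0=0\}$, and these patch together. This proves (1). The union of all developments in this gauge is the maximal one, which proves (2). ∎

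**Proof of Corollary 1.5.** The free sea is Hadamard, and its current vanishes by Lorentz invariance. Thus $f=J$. Choose $R$ so large that the causal future of $\operatorname{supp}J$, up to time $T_0$, stays away from the lateral boundary of $\Omega_{T_0}$. By causality all iterates are supported in that causal future. The solution of Theorem 1.4 therefore extends by zero to the slab. ∎

### 2.3 Proofs of Lemmas 2.1, 2.2 and 2.4

**Proof of Lemma 2.1.** Integrating (2) along rays gives
$$V_n=-V_0\int_0^1t^{n-1}\,(V_0^{-1}LV_{n-1})(y+tz,y)\,dt .$$
So $V_n$ involves at most $2n$ derivatives of $A$. It is a sum of products of an even number of Dirac matrices.

Let $\theta$ be a formal variable and $k_n=\theta^{n-2}\exp(-\sigma/4\theta)$. Then
$$\partial_\mu k_n=\tfrac12z_\mu k_{n-1},\qquad(\partial_\theta+\Box)k_n=nk_{n-1}.$$
Moreover $L=\nabla^\mu\nabla_\mu+\frac i2\gamma^\mu\gamma^\nu F_{\mu\nu}+m^2$. Hence a formal series $\sum_{n\ge0}Y_nk_n$ with smooth coefficients is annihilated by $\partial_\theta+L$ exactly when $(n+z\cdot\nabla^x)Y_n=-LY_{n-1}$ for all $n$. Such a series is determined by $Y_0(x,x)$.

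One solution is $\mathcal K=\sum V_nk_n$. Another is $\hat\nabla\mathcal K+\mathcal K\overleftarrow\nabla$, because $L$ commutes with $\hat\nabla$ and $\overleftarrow\nabla$. Its coefficient of $k_n$ is
$$\hat\nabla V_n+V_n\overleftarrow\nabla+\tfrac12[\hat z,V_{n+1}].$$
This is zero for $n=-1$. For $n=0$ it vanishes on the diagonal, since $\nabla^xV_0$ and $\nabla^yV_0$ do. Therefore
$$\hat\nabla\mathcal K=-\mathcal K\overleftarrow\nabla .\tag{12}$$
Applying (12) twice shows that $\mathcal K$ also solves the corresponding equation in $y$:
$$(n-z\cdot\nabla^y)V_n=-V_{n-1}(\overleftarrow\nabla^2+m^2).\tag{13}$$

For (1), note that $\partial_\mu h_n=\frac12z_\mu h_{n-1}$ and $\Box h_n=nh_{n-1}+c_n\sigma^{n-2}$, with constants $c_n$ that vanish for $n=0,1$. Also $h_n\in C^{n-2}$ for $n\ge2$, and $h_n$ is affine in $\log\lambda$. For $H=\sum_{n=0}^NV_nh_n$, the equations (2) give
$$LH=(LV_N)h_N+\sum_{n=2}^Nc_n\sigma^{n-2}V_n,\qquad p_N=(i\hat\nabla+m)H+\tfrac i2\hat zV_{N+1}h_N .$$
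Since $D(i\hat\nabla+m)=-L$, the claim on $Dp_N$ follows. Its $C^{N-3}$ norm involves at most $(2N+3)+(N-3)=3N$ derivatives of $A$. By (12) we also have
$$p_N=H(-i\overleftarrow\nabla+m)+\tfrac i2V_{N+1}\hat zh_N,$$
and (13) gives the claim on $p_N\overleftarrow D$ in the same way.

For (2), the series $\mathcal U=i\hat\nabla\mathcal K=\sum U_nk_n$ also satisfies (12). Take the trace and use that $\partial^x+\partial^y$ annihilates functions of $z$. This gives $(\nabla^x_\mu+\nabla^y_\mu)\operatorname{tr}\gamma^\mu U_n=0$ for each $n$. Together with $\operatorname{tr}\gamma^\mu V_n=0$, it proves (2).

For (3), equation (13) shows that $\gamma^0\mathcal K(y,x)^*\gamma^0$ is a formal solution with the normalization of $\mathcal K$. So it equals $\mathcal K$. By (12) the same symmetry holds for $\mathcal U$, and $h_n(-z)^*=h_n(z)$. ∎

**Proof of Lemma 2.2.** For $y\in\Gamma$, solve $D\rho=-Dp_N$ in $x$ with data $\rho_0$. Then, for each $x$, solve $\rho\overleftarrow D=-p_N\overleftarrow D$ in $y$. The continuous function $D\rho+Dp_N$ satisfies the homogeneous equation in $y$ with zero data, so it vanishes.

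Both steps are linear symmetric hyperbolic problems on $\Omega_T$, with the other variable as a parameter. In each step, the energy estimates and the embedding $H^{k+2}\subset C^k$ on time slices cost two derivatives. This gives the bound and uniqueness. The coefficients, sources and data are holomorphic, and hence so is $\rho$. ∎

**Proof of Lemma 2.4.** Part (1) follows by integrating (5) along the segment from $\tilde a$ to $a$.

For (2), translate both $A^0$ and $\omega^0$ by $\beta\in\mathbb R^4$, and call the resulting pair $u^0_\beta$. The map $\beta\mapsto u^0_\beta$ is smooth for $\|\cdot\|$. Indeed, $\omega^0-p_N$ is the sum of an arbitrarily regular function and finitely many smooth multiples of the translation invariant functions $h_n\in C^{16}$, $n>17$. Denote the derivatives at $\beta=0$ by $\partial^\alpha u^0$.

Translation covariance gives $j[u^0+a](x+\beta)=j[u^0_\beta+a(\cdot+\beta)](x)$. By the chain rule, for $1\le|\alpha|\le s-1$, the function $\partial^\alpha j[u^0+a]$ is a sum of terms
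$$j^{(k)}[u^0+a](v_1,\dots,v_k),\qquad v_i\in\{\partial^{\alpha_i}u^0,\ \partial^{\alpha_i}a\},\qquad \alpha_i\neq0,\quad\sum_i\alpha_i=\alpha .$$
Subtract $\partial^\alpha j[u^0]$ and $\mathcal L\partial^\alpha a$. Three kinds of terms remain.

- The term $(j'[u^0+a]-\mathcal L)\partial^\alpha a$ is bounded by (5).
- Terms in which no $v_i$ contains $a$ occur as differences between the base points $u^0+a$ and $u^0$. By (4) they are at most $C\|a\|_{C^r}$.
- In the other terms, $k\ge2$. Use the symmetry of $j^{(k)}$ to put the highest derivative of $a$ into the first slot, and apply (6). Every other derivative of $a$ has order at most $(s-1)/2$. Since $s\ge s_0$, its $C^r$ norm is at most $C\|a\|_{s-1,T}$.

The case $\alpha=0$ is part (1) with $\tilde a=0$. ∎

### 2.4 Proof of Theorem 2.3

Fix $x$ in the interior of $\Omega_T$ with $x^0\geq0$. By (4), the map $a\mapsto j'[u]a(x)$ is a distribution on $\{y^0>-1\}$, supported in $\operatorname{Past}(x)$. We compute it away from $x$. Then we bound the contact terms at $x$ by scaling, as in the splitting of causal distributions [EG].

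**Step 1: The kernel away from $x$.** Let $\omega^\pm=p_N^\pm+\rho^\pm$ be the bisolutions of Lemma 2.2 for the boundary values $z^0\pm i0$ and the same $\rho_0$. Thus $\omega^+=\omega$, $\rho^+=\rho$, and $\rho^\pm$ are bounded in $C^{10}$ by $C(K)$.

At $z^0=0$ we have $h_n^+=h_n^-$ for $n\ge0$, and $\partial_0(h_0^+-h_0^-)=-i\delta(\mathbf z)$. Hence $S=\omega^+-\omega^-$ has the data $\gamma^0\delta(\mathbf z)$ on $\Gamma\times\Gamma$. So $S\gamma^0$ is the kernel of the Dirac evolution.

Let $a$ be supported in $\{-1<y^0<x^0\}$. Varying $A$ by $a$ changes neither the data of $\omega$ nor $p_N$ near $(x,x)$. Duhamel's formula gives
$$\delta\omega=-i(S\hat a\,\omega^+-\omega^+\hat a\,S)=-i(\omega^+\hat a\,\omega^--\omega^-\hat a\,\omega^+),$$
where products denote composition of kernels.

The singular parts of $\omega^\pm(x,y)$ and $\omega^\mp(y,x')$ are smooth multiples of boundary values from the same half-plane in $y^0$. Their product is therefore defined and continuous in $x'$. Setting $x'=x$, we find that $j'[u]$ has the kernel
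$$-i\operatorname{tr}\big[\gamma^\mu\omega^+(x,y)\gamma^\nu\omega^-(y,x)-\gamma^\mu\omega^-(x,y)\gamma^\nu\omega^+(y,x)\big],\qquad z^0>0 .\tag{14}$$

**Step 2: Its singularities.** The function $\rho^--\rho^+=p_N^+-p_N^--S$ is $C^{10}$ and vanishes at space-like separation. For causal $z$, Taylor's formula bounds it by $C(|z^0|-|\mathbf z|)^{10}\le C|\sigma|^5$. Replacing $\rho^-$ by $\rho$ in (14) therefore costs a bounded kernel $b_0(x,y)$, supported in $y\in\operatorname{Past}(x)$.

After this replacement, $\omega^\pm$ are the two boundary values of the single expression
$$-\frac{i\,V_0\hat z}{2\pi^2\sigma^2}-\frac{U_0+mV_0}{4\pi^2\sigma}+b_1\log\sigma+b_2,\qquad \|b_1\|_{C^{10}}+\|b_2\|_{C^{10}}\le C(K).$$
Write $\operatorname{disc}$ for the boundary value at $z^0+i0$ minus that at $z^0-i0$. Multiplying out (14) produces three kinds of terms.

(a) In the term of order $\sigma^{-4}$ the phases cancel. Using Lemma A.1, it equals
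$$-\frac i{\pi^4}\operatorname{disc}\frac{2z^\mu z^\nu+g^{\mu\nu}\sigma}{\sigma^4}=-\frac{i}{12\pi^4}(\partial^\mu\partial^\nu-g^{\mu\nu}\Box)\operatorname{disc}\sigma^{-2}=\frac1{12\pi^2}(g^{\mu\nu}\Box-\partial^\mu\partial^\nu)E_1 .$$
For $m=0$ and $u=0$ there is no other term. So this is the kernel of $\mathcal L$ away from $x$.

(b) In the terms of order $\sigma^{-3}$, the contribution of $mV_0$ is a trace of three Dirac matrices and vanishes. The contribution of $U_0$ has a factor $\hat z$. It has a second factor of $z$ because $U_0(x,x)=0$. These terms thus have the form $b(x,y)\operatorname{disc}(z_\kappa z_\iota\sigma^{-3})$.

(c) All remaining terms have the form $b(x,y)\operatorname{disc}(\sigma^{-2}\log^q\sigma)$ with $q\le2$, after absorbing powers of $\sigma$ into $b$.

In (b) and (c), $\|b\|_{C^{10}}\le C(K)$. By Lemma A.1, the kernel of $j'[u]-\mathcal L$ away from $x$ is therefore $b_0$ plus a finite sum of terms
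$$b(x,y)E(x-y),\qquad E\in\{E_1,\ E_2,\ E_3,\ \partial_\kappa\partial_\iota R_1\}.$$
This expression is also defined as a distribution at $y=x$. Call the resulting operator $\mathcal R$. By Lemma A.3,
$$\|\mathcal Ra\|_{0,T}\le C(K)\|a\|_{1,T}\tag{15}$$
for $a$ vanishing in the past. The difference is supported at $x$, so it is a finite sum
$$(j'[u]-\mathcal L-\mathcal R)a(x)=\sum_\alpha c_\alpha(x)\,\partial^\alpha a(x).\tag{16}$$

**Step 3: Scaling.** Let $\phi$ be a test potential supported in $|y|<1/2$, and put $a_\ell(y)=\phi((y-x)/\ell)$ for small $\ell>0$. Define
$$A^\ell(y)=\ell A(x+\ell y),\qquad \rho^\ell(y,y')=\ell^3\rho(x+\ell y,x+\ell y').$$
Replace $(m,\lambda)$ by $(\ell m,\lambda/\ell)$. Then $V_n$, $U_n$ and $h_n$ scale with the factors $\ell^{2n}$, $\ell^{2n+1}$ and $\ell^{2-2n}$. So $p_N$ scales with $\ell^3$, like $\rho$.

Pose the rescaled problem on a fixed cone containing the origin in its interior. Let $u^\ell$ consist of $A^\ell$ and the restriction of $\rho^\ell$ to time $-1$. The perturbation $a_\ell$ does not affect that restriction, and it rescales to $\ell\phi$. Displaying the parameters as subscripts, we obtain
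$$j'_{m,\lambda}[u]\,a_\ell(x)=\ell^{-2}\,j'_{\ell m,\lambda/\ell}[u^\ell]\,\phi(0),\qquad \mathcal La_\ell(x)=\ell^{-2}\,j'_{0,\lambda/\ell}[0]\,\phi(0).$$

Now $\ell m=O(\ell)$ and $\|A^\ell\|_{C^r}=O(\ell)$, and the data of $\rho^\ell$ are $O(\ell^3)$ in $C^{10}$. Apply (4), in its version with $C^{10}$ data and variable mass, with $k=1$ and $k=2$. This gives
$$\mathcal La_\ell(x)=O(\ell^{-2}|\log\ell|),\qquad (j'[u]-\mathcal L)a_\ell(x)=O(\ell^{-1}|\log\ell|).\tag{17}$$
The kernels $E$ are homogeneous of degree $-4$ up to logarithms, so $\mathcal Ra_\ell(x)=O(|\log\ell|^3)$.

**Step 4: Contact terms.** Insert $a_\ell$ into (16). The right side becomes $\sum_\alpha c_\alpha(x)\ell^{-|\alpha|}\partial^\alpha\phi(0)$, and the left side is $o(\ell^{-2})$. Since $\phi$ is arbitrary, $c_\alpha=0$ for $|\alpha|\ge2$.

To bound the remaining coefficients, take a smooth function of time that vanishes for $y^0\le-1/2$ and equals one for $y^0\ge-1/4$. Test (16) on this function times affine functions of $y-x$. Estimate (4) and Lemma A.3 give $|c_\alpha(x)|\le C(K)$. Together with (15), this proves (5).

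It remains to prove part (1). The operator $\mathcal L$ is Poincaré covariant and has divergence-free range. By Step 2(a), it differs from $(12\pi^2)^{-1}\log\Box\,\mathcal M$ by a Lorentz covariant differential operator with constant coefficients. By (17), this operator has order at most two. It is therefore a combination of $g^{\mu\nu}$, $g^{\mu\nu}\Box$ and $\partial^\mu\partial^\nu$, and conservation makes it a multiple of $\mathcal M$. The multiple is real because $j$ is real. ∎

## Appendix

We use the following formulas from [R]. On $\{z^0>0\}$,
$$(-\sigma)_+^{\nu-2}=2^{2\nu-1}\pi\,\Gamma(\nu)\Gamma(\nu-1)\,R_\nu ,$$
where $\Gamma(\cdot)$ is Euler's function. After conjugation with the weight $\exp(-\tau x^0)$, $\tau>0$, convolution with $R_\nu$ is the Fourier multiplier $w^{-\nu}$, where
$$w=(\tau+i\xi_0)^2+|\boldsymbol\xi|^2 .$$
Put $\langle\xi\rangle^2=\tau^2+\xi_0^2+|\boldsymbol\xi|^2$. The factorization $w=(\tau+i\xi_0+i|\boldsymbol\xi|)(\tau+i\xi_0-i|\boldsymbol\xi|)$ shows that
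$$\tau^2\le\tau\langle\xi\rangle\le|w|\le\langle\xi\rangle^2 .\tag{18}$$

**Lemma A.1.** *On $\{z^0>0\}$:*

1. *$\operatorname{disc}\sigma^{-2}=-i\pi^2E_1$;*
2. *$\operatorname{disc}(\sigma^{-2}\log^q\sigma)$ is a linear combination of $E_1,\dots,E_{q+1}$;*
3. *$\operatorname{disc}(z_\kappa z_\iota\sigma^{-3})$ is a linear combination of $\partial_\kappa\partial_\iota R_1$ and $E_1$.*

*Proof.* We have $\operatorname{disc}\sigma^{\nu-2}=-2i\sin(\pi\nu)(-\sigma)_+^{\nu-2}=c(\nu)R_\nu$, with
$$c(\nu)=-i\pi4^\nu\sin(\pi\nu)\,\Gamma(\nu)\Gamma(\nu-1).$$
This function has a simple pole at $0$ with residue $i\pi^2$, and $R_0=\delta$ vanishes on $\{z^0>0\}$. Expanding at $\nu=0$ gives (1) and (2). For (3), use that $c$ is regular at $1$ and that $\partial_\kappa\partial_\iota\sigma^{-1}=2g_{\kappa\iota}\sigma^{-2}+8z_\kappa z_\iota\sigma^{-3}$. ∎

**Lemma A.2.** *The operator $G$ of (8) is convolution with a distribution supported in the forward cone. It inverts $-\kappa\log(\Box/\Lambda^2)$ on $\mathcal X_T$, and $\|Gv\|_{0,t}\le C\|v\|_{0,t}$ for $v\in\mathcal X_T$ and $t\le T$.*

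*Proof.* Take $\tau>\Lambda$. By (18), $\Box^{-\nu}$ has norm at most $\tau^{-2\nu}$ on the weighted $L^2$ space. So the integral (8) converges in norm, and its multiplier is $-1/(\kappa\log(w/\Lambda^2))$. The support property is inherited from the $R_\nu$. It implies that $Gv$ on $\Omega_t$ is unchanged if $v$ is replaced by $1_{\Omega_t}v$, which gives the bound. ∎

**Lemma A.3.** *Let $E\in\{E_1,E_2,E_3,\partial_\kappa\partial_\iota R_1\}$ and $b\in C^{10}(\Omega_T\times\Omega_T)$. For smooth $a$ vanishing for $y^0\le-1/2$, put*
$$\mathcal Ta(x)=\int E(x-y)\,b(x,y)\,a(y)\,dy .$$
*Then*
$$\|\mathcal Ta\|_{0,T}\le C\|b\|_{C^{10}}\|a\|_{1,T},\qquad \sup_{\Omega_T}|\mathcal Ta|\le C\|b\|_{C^{10}}\|a\|_{C^4}.$$

*Proof.* Take $\tau=1$. By (18), the multipliers of these kernels are bounded by $C\langle\xi\rangle$. Hence convolution with $E$ maps $H^1$ to $L^2$ on bounded sets, and $E$ has order at most four. The second inequality follows.

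For the first, extend $a$ and $b$ with comparable norms and with compact support in a fixed large cube, keeping $a=0$ for $y^0\le-1$. By causality this does not change $\mathcal Ta$ on $\Omega_T$. Expand $b$ in a Fourier series in $y$:
$$b(x,y)=\sum_kb_k(x)\exp(ik\cdot y),\qquad \sup|b_k|\le C(1+|k|)^{-10}\|b\|_{C^{10}} .$$
The series converges in $C^4$ with respect to $y$. Its $k$-th term contributes at most $C(1+|k|)^{-9}\|b\|_{C^{10}}\|a\|_{1,T}$, and this is summable over a four-dimensional lattice. ∎
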